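\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\eq}{\mathrm{eq}}
\newcommand{\conv}{\mathrm{conv}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{The sharp exponent for almost equilateral sets in Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how many points can be placed in an $n$-dimensional Banach space so that all their mutual distances agree up to a factor $1+\eps$. It has been an open question whether this number is always exponential in $n$. For every $\delta>0$ we find $\eps>0$ and spaces of every large dimension in which it is at most $\exp(n^{1/2+\delta})$. The norm is built recursively from random functionals and random hypergraphs. The exponent $1/2$ cannot be lowered, because every space contains $\exp(n^{1/2-o(1)})$ such points.
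\end{abstract}

\section{Introduction}

A comparison of volumes shows that the unit ball of any $n$-dimensional Banach space contains $2^n$ points at mutual distances at least $1/2$. In Euclidean space the concentration of measure gives much more. For every $\eps>0$ there is a set of $e^{c(\eps)n}$ points that is \emph{$(1+\eps)$-equilateral}, meaning that its largest distance is at most $1+\eps$ times its smallest nonzero distance. Let $\eq(X,\eps)$ be the largest cardinality of such a set in a real Banach space $X$. The question that concerns us is whether
\begin{equation}
\eq(X,\eps)\geq e^{c(\eps)\dim X} \label{question}
\end{equation}
for all finite dimensional $X$.

Bastero, Bernu\'{e}s and Kalton \cite{BBK} proved (\ref{question}) for spaces with a $1$-subsymmetric basis; see \cite{BPS} for Schatten classes. The general question motivated the work of Arias-de-Reyna, Ball and Villa \cite{ABV}. They showed that most pairs of points in the unit ball are at distance at least $\sqrt2-o(1)$, and so recovered a theorem of Bourgain which gives (\ref{question}) whenever $1+\eps>\sqrt2$ (see also \cite[Section 2.2]{OR}). For small $\eps$, the best general estimate that we know of in the literature comes from the theorem of Alon and Milman \cite{AM} on subspaces close to $\ell_2^m$ or $\ell_\infty^m$. It gives $\log\eq(X,\eps)\geq\exp(c(\eps)\sqrt{\log n})$ for large $n=\dim X$.

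We show that (\ref{question}) is false and find the power of the dimension that replaces it in the almost-isometric range. That power is $1/2$.

\section{Main results}

\subsection{The upper bound}

The principal result of the paper is the following construction.

\begin{theorem}
\label{upper}Let $L\geq2$ be an integer and let $\eps=10^{-3L-2}$. For every $n\geq n_0(L)$ there is a real Banach space $X$ of dimension $n$ such that
\begin{equation*}
\eq(X,\eps)\leq\exp\left(5n^{1/2+3/L}\right).
\end{equation*}
\end{theorem}

Here is an outline. We begin with the maximum of $N\approx e^{\sqrt n}$ Gaussian functionals, that is, with a random subspace of $\ell_\infty^N$ as in \cite{FJ}. We then add $L$ levels of new functionals, each level slightly longer than the one before. Every functional has a root in $\{1,\ldots,N\}$. A functional of level $j+1$ is assembled from functionals of level $j$ whose roots lie in edges of a random hypergraph. Restricting the admissible combinations by a coding is an idea from the constructions of Maurey and Rosenthal \cite{MR} and Gowers and Maurey \cite{GM}.

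In a very large almost equilateral set, a typical difference has few large coordinates. The hypergraphs are locally sparse, so such a difference cannot be normed at the top level. It is therefore normed at a lower level $j$, and we show that the roots involved must vary a great deal over the set. The hypergraphs are also expanders, so two of the points then supply the parts of a functional of level $j+1$. These two points are too far apart.

\subsection{The lower bound}

The next result shows that the exponent $1/2$ in Theorem \ref{upper} is the right one.

\begin{theorem}
\label{lower}There is a universal constant $C>0$ such that for all $0<\eps<1/2$, all $n\geq n_0(\eps)$ and every real Banach space $X$ of dimension $n$,
\begin{equation*}
\eq(X,\eps)\geq\exp\left(\sqrt n\,(\log n)^{-C/\eps}\right).
\end{equation*}
\end{theorem}

We split each norming functional into a member of a small net and a remainder of small Euclidean length. As in Fresen's proof of the isomorphic Dvoretzky theorem \cite{Fr}, concentration is then applied to a substitute for the norm that has a smaller Lipschitz constant. If the contribution of the net cannot be suppressed, we find instead about $\sqrt n$ vectors with small Rademacher averages. This alternative is related to Pisier's dichotomy for subspaces of $\ell_\infty^N$, for which see \cite{AT} and its references.

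\subsection{Related observations}

Let $h(n,\eps)$ be the minimum of $\log\eq(X,\eps)$ over all $n$-dimensional $X$. Let $n(m,\eps)$ be the least $n$ such that the equilateral metric space on $m$ points embeds with distortion $1+\eps$ into every $n$-dimensional space.

\begin{corollary}
\label{exponent}There is a universal constant $C>0$ such that for $0<\eps\leq10^{-8}$, and for $n$ and $m$ large enough in terms of $\eps$,
\begin{gather*}
n^{1/2}(\log n)^{-C/\eps}\leq h(n,\eps)\leq n^{1/2+C/\log(1/\eps)},\\
(\log m)^{2-C/\log(1/\eps)}\leq n(m,\eps)\leq(\log m)^2(\log\log m)^{C/\eps}.
\end{gather*}
\end{corollary}

Theorem \ref{upper} also limits the concentration of the distance between two random points, whatever their common distribution.

\begin{corollary}
\label{noconc}Let $X$ and $\eps$ be as in Theorem \ref{upper}. For any i.i.d.\ random vectors $x,y$ in $X$ and any $\alpha>0$,
\begin{equation*}
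\PP\{\|x-y\|\notin[\alpha,(1+\eps)\alpha]\}\geq\exp\left(-10n^{1/2+3/L}\right).
\end{equation*}
\end{corollary}

Our exponents meet in the limit $\eps\to0$. We do not determine the exponent for an individual value of $\eps$.

\begin{problem}
Is it true that for each $\eps>0$ there is $\delta>0$ with $h(n,\eps)\geq n^{1/2+\delta}$ for all large $n$?
\end{problem}

\section{Background}

We write $|\cdot|$ for the Euclidean norm and for cardinality, $B_2^n$ for the Euclidean ball, and $[N]=\{1,\ldots,N\}$. Positive universal constants, which may change between occurrences, are written $c$ and $C$. The standard Gaussian measure is $\gamma_n$, a vector with this law is $g$, and $(\xi_i)$ are independent uniform signs. The ball $2B_2^n$ has a $1/n$-net of at most $(5n)^n$ points. Proofs of the following standard facts can be found in \cite{AGM,BLM,Le,Pi}.

Let $T\subset\R^n$ and $w=\E\sup_{t\in T}\ip{g}{t}$. By Sudakov's inequality, for each $h\geq1$ the set $T$ contains a Euclidean $Cw/\sqrt h$-net of at most $e^h$ points. If $T$ is symmetric then $T\subset CwB_2^n$. If $T$ consists of $m$ points at mutual distances at least $\rho$, the Sudakov--Fernique comparison with independent variables gives
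\begin{equation}
w\geq(1-o(1))\rho\sqrt{\log m}\qquad(m\to\infty). \label{SF}
\end{equation}
Anderson's inequality says that translating a symmetric convex set does not increase its Gaussian measure. If $\gamma_n$ is conditioned on a convex set of positive measure, then a $b$-Lipschitz function differs from its median by more than $t$ with probability at most $Ce^{-ct^2/b^2}$.

Suppose that each of $Y_1,\ldots,Y_m$ is a sum of independent centered terms bounded by $b$ and has variance at most $v$. Bernstein's inequality implies
\begin{equation}
\E\max_i|Y_i|\leq C\left(\sqrt{v\log2m}+b\log2m\right). \label{Bern}
\end{equation}
A subset of $\{-1,1\}^D$ \emph{shatters} $J\subset D$ if it projects onto $\{-1,1\}^J$. By the Sauer--Shelah lemma and Hoeffding's inequality, a subset that shatters no $J$ with $|J|\geq|D|/4$ has uniform measure at most $e^{-|D|/8}$.

\begin{theorem}[Pisier; Figiel and Tomczak-Jaegermann]
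\label{Kconv}Let $X$ have dimension $n\geq2$ and unit ball $K$. For any map $\xi\mapsto x_\xi$ from $\{-1,1\}^d$ to $K$, the vectors $w_i=\E\,\xi_ix_\xi$ satisfy $\E\|\sum\xi_iw_i\|\leq C\log n$. Moreover, $X$ can be identified with $\R^n$ so that $\E\|g\|=1$ and $\E\|g\|_*\leq Cn\log n$.
\end{theorem}

In that position Urysohn's inequality gives $\mathrm{vol}_n(K)^{1/n}\leq C\log n$.

A class $\mathcal F$ of real functions \emph{$\theta$-shatters} the points $t_1,\ldots,t_d$ if there are numbers $h_i$ with the following property. For every $\xi\in\{-1,1\}^d$, some $f\in\mathcal F$ has $f(t_i)\geq h_i+\theta$ when $\xi_i=1$ and $f(t_i)\leq h_i$ when $\xi_i=-1$. We use a slightly weakened form of \cite[Theorem 4.4]{RV}.

\begin{theorem}[Rudelson and Vershynin]
\label{RV}Let $\mathcal F$ be a class of functions from a finite set $T$ to $[-1,1]$, and let $0<\alpha<1$ and $0<\tau<1/2$. Suppose that $\mathcal F$ contains $m$ functions at mutual uniform distances at least $\tau$. Then $\mathcal F$ $c\alpha\tau$-shatters $d$ points, where
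\begin{equation*}
\log m\leq Cd\,\log\left(\frac{C|T|}{\alpha\tau}\right)\log^\alpha(C|T|).
\end{equation*}
\end{theorem}

Finally, let $x,y$ be i.i.d.\ vectors in $X$, let $\alpha>0$ and let $0<\delta\leq1$. Taking $\lceil\delta^{-1/2}\rceil$ independent copies and using the union bound shows that
\begin{equation}
\PP\{\|x-y\|\notin[\alpha,(1+\eps)\alpha]\}\leq\delta\quad\Longrightarrow\quad\eq(X,\eps)\geq\delta^{-1/2}. \label{sample}
\end{equation}

\section{The upper bound}

Throughout this section $L$ and $\eps$ are as in Theorem \ref{upper}, and $n$ is sufficiently large in terms of $L$. Set
\begin{equation*}
k=\sqrt n,\qquad\sigma=n^{1/L},\qquad N=\lceil e^k\rceil,\qquad s=\lceil20k\log n\rceil,\qquad\eta_j=100^j\eps.
\end{equation*}
Note that $8^L\eta_L\leq0.01$. Let $\mathcal K$ be the set of powers of two in $[\log^2n,2k]$, so that $|\mathcal K|\leq\log n$. For $\kappa\in\mathcal K$ set
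\begin{equation*}
p_\kappa=e^{-\kappa/8},\qquad q_\kappa=\lceil e^{\kappa/2}\rceil,\qquad r_\kappa=\lceil k\sigma/\kappa\rceil.
\end{equation*}
Then $r_\kappa\leq n$ and $k\sigma\leq\kappa r_\kappa\leq2k\sigma$.

\subsection{Construction of the norm}

Given $u_1,\ldots,u_N\in\R^n$, write
\begin{equation*}
G(z)=\max_a|\ip{u_a}{z}|,\qquad T(z)=\{a\in[N]:|\ip{u_a}{z}|\geq0.9\}.
\end{equation*}

\begin{lemma}
\label{vectors}The vectors $u_a$ can be chosen with the following properties.
\begin{enumerate}
\item[(a)] $|u_a|^2\leq k$ for all $a$.
\item[(b)] If $m\leq n^4$ and $x_1,\ldots,x_m$ have mutual Euclidean distances at most $0.8$, then $|\bigcup_{i,l}T(x_i-x_l)|\leq ms$. In particular, $|T(z)|\leq2s$ whenever $|z|\leq0.8$.
\item[(c)] Among any $m_0=\lceil e^{0.9k}\rceil$ points with mutual Euclidean distances in $[0.77,2]$ there are two, $x$ and $y$, with $G(x-y)>1$.
\end{enumerate}
\end{lemma}

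\begin{proof}
Let the $u_a$ be independent copies of $g/\sqrt{2k}$. Property (a) fails with probability at most $Ne^{-cn}$. In (b) and (c) we may translate the points into $2B_2^n$ and then move them to a fixed $1/n$-net $\mathcal N$. Given (a), this changes all distances and all numbers $\ip{u_a}{x_i-x_l}$ by $o(1)$.

For (b), fix an $m$-tuple in $\mathcal N$ with distances at most $0.81$. For each $a$,
\begin{equation*}
\PP\left\{\max_{i,l}\ip{u_a}{x_i-x_l}\geq0.89\right\}\leq m^2e^{-(0.89/0.81)^2k}\leq m^2e^{-1.2k}.
\end{equation*}
The probability that this happens for $ms$ values of $a$ is at most $(Nm^2e^{-1.2k})^{ms}\leq e^{-kms/10}\leq n^{-2nm}$. The sum over all $m$ and all of the at most $(5n)^{nm}$ tuples is $o(1)$.

For (c), fix an $m_0$-tuple in $\mathcal N$ with distances at least $0.76$. By (\ref{SF}), the variable $\max_{i,l}\ip{u_a}{x_i-x_l}$ has mean at least $(1-o(1))\,0.76\sqrt{1.8}>1.015$. Its variance is at most $8/k$, so it exceeds $1.01$ with probability at least $1/2$. It fails to do so for every $a$ with probability at most $2^{-N}$, and $(5n)^{nm_0}2^{-N}=o(1)$.
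\end{proof}

\begin{lemma}
\label{triples}For each $\kappa\in\mathcal K$ there is $E_\kappa\subset[N]^3$ with the following properties.
\begin{enumerate}
\item[(a)] If $S\subset[N]$ and $|S|\leq n^5$, then $\kappa|E_\kappa\cap S^3|\leq20k|S|$.
\item[(b)] If $a\in[N]$, and $f,f'\in\R^N$ have $\ell_1$ norms at most $1$ and $\ell_\infty$ norms at most $1/q_\kappa$, then
\begin{equation*}
\Big|\sum_{b,b'}f(b)f'(b')\left(p_\kappa^{-1}\mathbf 1_{E_\kappa}(a,b,b')-1\right)\Big|\leq n^{-10}.
\end{equation*}
\end{enumerate}
\end{lemma}

\begin{proof}
Write $p=p_\kappa$ and $q=q_\kappa$, and include each triple independently with probability $p$. If $|S|=m\leq n^5$ then $m^3p\leq e^{-\kappa/10}$, since $\kappa\geq\log^2n$. So $S$ violates (a) with probability at most $(m^3p)^{20km/\kappa}\leq e^{-2km}$, and $\sum_{m\geq1}N^me^{-2km}=o(1)$.

In (b) it suffices by convexity to treat vectors with at most $q$ nonzero entries, each equal to $\pm1/q$. There are at most $N(2N+1)^{2q}\leq e^{4kq}$ choices of $(a,f,f')$. For each of them, Hoeffding's inequality bounds the probability of failure by $2\exp(-2n^{-20}p^2q^2)$. This is at most $e^{-5kq}$, because $p^2q\geq e^{\kappa/4}$ exceeds every fixed power of $n$.
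\end{proof}

Fix these vectors and sets. We define finite, possibly empty, sets $V_j(a)\subset\R^n$, whose elements are the functionals of \emph{level} $j$ with \emph{root} $a$. Let $V_0(a)=\{u_a,-u_a\}$. Let $V_{j+1}(a)$ consist of all vectors
\begin{equation}
v=\pm\frac12u_a+\frac1{4r}\sum_{i=1}^r(v_i+v_i'), \label{rec}
\end{equation}
where $\kappa\in\mathcal K$, $r=r_\kappa$, the triples $(a,b_i,b_i')$ for $1\leq i\leq r$ are distinct elements of $E_\kappa$, and $v_i\in V_j(b_i)$, $v_i'\in V_j(b_i')$. Each $V_j(a)$ is symmetric and is contained in $\conv\{\pm u_b:b\in[N]\}$. Hence its elements satisfy $|v|^2\leq k$ and $|\ip{v}{z}|\leq G(z)$. Let $X$ be $\R^n$ with the norm
\begin{equation}
\|z\|=\max\left\{\frac{|z|}2,\ \max_{0\leq j\leq L}\ \max_{a\in[N]}\ \max_{v\in V_j(a)}\frac{\ip{v}{z}}{1+\eps-\eta_j}\right\}, \label{norm}
\end{equation}
where empty sets are ignored. Since $\eta_0=\eps$, we have $G(z)\leq\|z\|$.

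Suppose that $G(z)\leq1$. Then the \emph{deficit} $d_z(v)=1-\ip{v}{z}$ is nonnegative for every $v\in V_j(a)$. For $v$ as in (\ref{rec}),
\begin{equation}
d_z(v)=\frac12d_z(\pm u_a)+\frac1{4r}\sum_{i=1}^r\left(d_z(v_i)+d_z(v_i')\right). \label{deficit}
\end{equation}
It follows that at every level,
\begin{equation}
v\in V_j(a)\quad\Longrightarrow\quad|\ip{u_a}{z}|\geq1-2d_z(v). \label{root}
\end{equation}
Let $R_j(z,\eta)$ be the set of $a$ such that $d_z(v)\leq\eta$ for some $v\in V_j(a)$. By (\ref{root}), $R_j(z,\eta)\subset T(z)$ when $\eta\leq0.05$.

\begin{lemma}
\label{top}If $G(z)\leq1$ and $|z|\leq0.8$, then $R_L(z,\eta_L)=\emptyset$.
\end{lemma}

\begin{proof}
Put $S_j=R_j(z,8^{L-j}\eta_L)$. These sets are contained in $T(z)$, which has at most $2s$ elements. Let $a\in S_{j+1}$, with a witness $v$ of the form (\ref{rec}). By (\ref{deficit}) and Markov's inequality, at least $r/2$ indices $i$ satisfy $d_z(v_i)+d_z(v_i')\leq8^{L-j}\eta_L$. For these indices $b_i,b_i'\in S_j$. Thus, for some $\kappa$, the index $a$ is the first entry of at least $r_\kappa/2$ triples in $E_\kappa\cap(S_j\cup S_{j+1})^3$. Lemma \ref{triples}(a) now gives
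\begin{equation*}
\frac{k\sigma}2|S_{j+1}|\leq\sum_{\kappa\in\mathcal K}\kappa\left|E_\kappa\cap(S_j\cup S_{j+1})^3\right|\leq20k(\log n)\left(|S_j|+|S_{j+1}|\right).
\end{equation*}
So $|S_{j+1}|\leq80\sigma^{-1}(\log n)|S_j|$, and $|S_L|\leq2s(80\log n)^L/n<1$.
\end{proof}

\subsection{Regular subsets}

We use a density increment argument to obtain subgaussian tails on an arbitrary finite set. Let $\rho(B)$ be the radius of the smallest Euclidean ball containing $B$. The center of this ball, which we call the center of $B$, lies in $\conv B$.

\begin{definition}
A nonempty finite set $B\subset\R^n$ is $\lambda$-regular if every nonempty $B'\subset B$ satisfies $|B'|\leq|B|\exp\left(-\lambda(\rho(B)^2-\rho(B')^2)\right)$.
\end{definition}

\begin{lemma}
\label{regular}Let $\lambda>0$. Every nonempty finite set $D$ of Euclidean diameter at most $2$ has a $\lambda$-regular subset with at least $e^{-4\lambda}|D|$ points. If $x$ is uniform on a $\lambda$-regular set $B$ with center $\zeta$, then for all $t\geq0$ and all unit vectors $\theta$,
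\begin{equation}
\PP\{\ip{\theta}{x-\zeta}\geq t\}\leq e^{-\lambda t^2},\qquad\PP\{|x-\zeta|^2\leq\rho(B)^2-t\}\leq e^{-\lambda t}. \label{tails}
\end{equation}
\end{lemma}

\begin{proof}
For the first assertion, take a nonempty subset that maximizes $\log|B|-\lambda\rho(B)^2$. If $x\in B$ and $\ip{\theta}{x-\zeta}\geq t$, then $|x-\zeta-t\theta|^2\leq\rho(B)^2-t^2$. Both estimates now follow from the definition.
\end{proof}

Suppose from now on that Theorem \ref{upper} fails for the space (\ref{norm}). After scaling, there is a finite set $A$ with $\log|A|>5k\sigma^3$ and $1-\eps\leq\|x-y\|\leq1$ for all distinct $x,y\in A$. Its Euclidean diameter is at most $2$, and $G(x-y)\leq1$ for all $x,y\in\conv A$.

\begin{lemma}
\label{typical}Let $B\subset A$ be $\lambda$-regular with center $\zeta$, where $\lambda\geq k\sigma$. Let $x,y$ be independent and uniform on $B$. Then $\rho(B)\leq0.6$, $\PP\{|x-y|>0.8\}\leq e^{-2k}$, and
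\begin{equation}
\PP\{|\ip{v}{x-\zeta}|>\eps\}\leq2e^{-\eps^2\sigma}\qquad\text{whenever }|v|^2\leq k. \label{rare}
\end{equation}
\end{lemma}

\begin{proof}
Inequality (\ref{rare}) is immediate from (\ref{tails}). Expanding $|x-y|^2$ around $\zeta$ and applying (\ref{tails}) to the three terms gives
\begin{equation*}
\PP\left\{\left||x-y|^2-2\rho(B)^2\right|>0.01\right\}\leq4e^{-c\lambda}\leq e^{-2k}.
\end{equation*}
Suppose that $2\rho(B)^2\geq0.61$. Since $m_0^2e^{-2k}<1$, there are then $m_0$ points of $B$ whose squared distances are all at least $0.6>0.77^2$. This contradicts Lemma \ref{vectors}(c). Hence $2\rho(B)^2<0.61$, and the first two assertions follow.
\end{proof}

Fix a $k\sigma^3$-regular set $A_0\subset A$ with $|A_0|\geq e^{k\sigma^3}$, and translate $A$ so that the center of $A_0$ is $0$. Every $x\in A_0$ then satisfies $G(x)\leq1$ and $|x|\leq0.6$. For $0\leq j<L$ put
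\begin{equation*}
R_j(x)=R_j(x,43\eta_j).
\end{equation*}
As $43\eta_j\leq0.05$, this set is contained in $T(x)$ and has at most $2s$ elements.

\subsection{Entropy of the roots}

\begin{proposition}
\label{entropy}There is $j<L$ such that a proportion at least $1/(2L)$ of the points $x\in A_0$ satisfy
\begin{equation*}
|\{y\in A_0:R_j(y)=R_j(x)\}|\leq e^{-k\sigma^2/(2L)}|A_0|.
\end{equation*}
\end{proposition}

\begin{proof}
Let $\lambda=k\sigma^2$. We shall show that every fiber of the map $x\mapsto(R_j(x))_{j<L}$ has fewer than $e^{-\lambda}|A_0|$ points. This is enough. Indeed, call a value of $R_j$ frequent if its probability exceeds $e^{-\lambda/(2L)}$. There are at most $e^{\lambda/2}$ tuples of frequent values, so all $L$ values are frequent with probability at most $e^{-\lambda/2}\leq1/2$.

Suppose that some fiber has at least $e^{-\lambda}|A_0|$ points. It contains a $\lambda$-regular set $B$ with $|B|\geq e^{-5\lambda}|A_0|$. Let $\zeta$ be the center of $B$.

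\textbf{Step 1: the center is close to $0$.} Suppose that $t=|\zeta|-\lambda^{-1/2}$ is positive. By (\ref{tails}) for $B$, at least half of the points of $B$ satisfy $\ip{\zeta/|\zeta|}{x}\geq t$. By (\ref{tails}) for $A_0$, we get $\frac12e^{-5\lambda}\leq e^{-\lambda\sigma t^2}$. In all cases, then, $|\zeta|\leq\lambda^{-1/2}+\sqrt{6/\sigma}\leq\eps/2$.

Let $F$ be the union of $T(\zeta/\eps)$ and the sets $R_j(x)$ for $j<L$, which do not depend on $x\in B$. Then $|F|\leq2s(L+1)$, and $|\ip{u_a}{\zeta}|\leq\eps$ for all $a\notin F$.

\textbf{Step 2: choice of a pair.} Draw $m=n^4$ independent uniform points $x_1,\ldots,x_m$ from $B$. Say that $x_i$ \emph{owns} $a\in[N]$ if $|\ip{u_a}{x_i-\zeta}|>\eps$. With probability $1-o(1)$ the following hold:
\begin{enumerate}
\item[(i)] the points are distinct and their Euclidean distances are at most $0.8$;
\item[(ii)] no element of $F$ has an owner;
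\item[(iii)] no element of $[N]$ has more than $k$ owners.
\end{enumerate}
Indeed, by Lemma \ref{typical} the three probabilities of failure are at most $m^2(|B|^{-1}+e^{-2k})$, $2m|F|e^{-\eps^2\sigma}$ and $N(2me^{-\eps^2\sigma})^k$. Fix such a sample and let $S=\bigcup_{i,l}T(x_i-x_l)$. By Lemma \ref{vectors}(b), $|S|\leq ms\leq n^5$.

Discard a pair of sample points if they own a common element of $S$, or if each of them owns an entry of the same triple in some $E_\kappa\cap S^3$. By (iii) and Lemma \ref{triples}(a), the number of discarded pairs is at most
\begin{equation*}
k^2|S|+9k^2\cdot20k|S|\log n\leq Cmn^2\log^2n<\binom m2.
\end{equation*}
Take a remaining pair $x,y$ and put $z=x-y$. Each element of $T(z)$ is owned by at least one of $x$ and $y$, and hence by exactly one. This gives a partition $T(z)=T_x\cup T_y$. No triple in any $E_\kappa\cap T(z)^3$ has entries in both parts. By (ii) and Step 1,
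\begin{equation}
T(z)\cap F=\emptyset,\qquad|\ip{u_a}{y}|\leq2\eps\quad(a\in T_x). \label{own}
\end{equation}

\textbf{Step 3: a functional rooted in $T_x$ gains little from $y$.} We claim that
\begin{equation}
\ip{v}{y}\geq-2\eps-40\,d_z(v)\qquad(a\in T_x,\ v\in V_j(a)). \label{pure}
\end{equation}
For $j=0$ this follows from (\ref{own}). Assume it at level $j$, let $v$ be as in (\ref{rec}), and write $d_i=d_z(v_i)+d_z(v_i')$. If $d_i\leq0.05$, then $b_i,b_i'\in T(z)$ by (\ref{root}). They form a triple with $a$, so $b_i,b_i'\in T_x$, and the inductive hypothesis gives
\begin{equation*}
\ip{v_i+v_i'}{y}\geq-4\eps-40d_i.
\end{equation*}
If $d_i>0.05$, the same inequality holds because its left side is at least $-2G(y)\geq-2$. Summing over $i$ and using (\ref{deficit}) and (\ref{own}) proves (\ref{pure}) at level $j+1$.

\textbf{Step 4: the contradiction.} We have $\|z\|\geq1-\eps>|z|/2$. So there are $j\leq L$, $a\in[N]$ and $v\in V_j(a)$ with
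\begin{equation*}
\ip{v}{z}\geq(1-\eps)(1+\eps-\eta_j)\geq1-\eta_j.
\end{equation*}
Lemma \ref{top} shows that $j<L$, and (\ref{root}) shows that $a\in T(z)$. Exchanging $x$ with $y$ and $v$ with $-v$ if necessary, we may assume that $a\in T_x$. By (\ref{pure}),
\begin{equation*}
\ip{v}{x}=\ip{v}{z}+\ip{v}{y}\geq1-41\eta_j-2\eps\geq1-43\eta_j.
\end{equation*}
Thus $a\in R_j(x)\subset F$, contrary to (\ref{own}).
\end{proof}

\subsection{Two points that are too far apart}

\begin{proof}[Proof of Theorem \ref{upper}]
Fix $j<L$ as in Proposition \ref{entropy}. Let $x,y$ be independent and uniform on $A_0$.

\textbf{Step 1: choice of a scale.} List $R_j(x)$ in increasing order and pad the list with blanks to form a word of length $2s$. Let $e^{-H_t(x)}$ be the conditional probability of its $t$-th letter given the preceding letters. By Proposition \ref{entropy}, with probability at least $1/(2L)$,
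\begin{equation}
\sum_tH_t(x)\geq\frac{k\sigma^2}{2L}. \label{info}
\end{equation}
Also $\PP\{\max_tH_t\geq2k\}\leq2s(N+1)e^{-2k}=o(1)$.

Call the position $t$ \emph{$\kappa$-rare} if its letter is not blank and $H_t\geq\kappa$. This depends only on the first $t$ letters. Suppose that $\max_tH_t<2k$ and that for every $\kappa\in\mathcal K$ at most $r_\kappa$ positions are $\kappa$-rare. Every number in $[2\log^2n,2k)$ lies in $[\kappa,2\kappa)$ for some $\kappa\in\mathcal K$, and $H_t=0$ after the first blank. Therefore
\begin{equation*}
\sum_tH_t\leq2k+4s\log^2n+\sum_{\kappa\in\mathcal K}2\kappa r_\kappa\leq5k\sigma\log n,
\end{equation*}
which is incompatible with (\ref{info}). So there is $\kappa\in\mathcal K$ for which the set $\Omega$ of points with more than $r_\kappa$ positions that are $\kappa$-rare has probability at least $1/n$. Fix this $\kappa$, and write $p,q,r$ for $p_\kappa,q_\kappa,r_\kappa$.

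Let $b_0(x),b_1(x),\ldots$ be the letters at the successive $\kappa$-rare positions. Let $\Omega_i$ be the set on which $b_i$ exists, so that $\Omega=\Omega_r$. Partition $\Omega_i$ into \emph{$i$-cells} according to the initial segment of the word that ends with $b_i$. Given all earlier letters, the probability that a given position is $\kappa$-rare and carries a given letter $b$ is at most $e^{-\kappa}$. Hence for every $(i-1)$-cell $P$ and every $b\in[N]$,
\begin{equation}
\PP\{x\in\Omega_i,\ b_i(x)=b\mid x\in P\}\leq2se^{-\kappa}\leq1/q. \label{flat}
\end{equation}

\textbf{Step 2: imposing the triples.} We argue as in the counting lemma for quasirandom graphs. For $0\leq i\leq r$, let $\Lambda_i(x,y)=p^{-i}$ if $x,y\in\Omega_i$ and
\begin{equation*}
(b_0(x),b_l(x),b_l(y))\in E_\kappa\qquad\text{for all }1\leq l\leq i,
\end{equation*}
and let $\Lambda_i(x,y)=0$ otherwise. Let $i\geq1$, and let $f,f':A_0\to[-1,1]$ vanish outside $\Omega_i$. On a product $P\times P'$ of two $(i-1)$-cells, both $\Lambda_{i-1}$ and $b_0(x)$ are constant. By (\ref{flat}), Lemma \ref{triples}(b) applies to the vectors
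\begin{equation*}
b\mapsto\E[f\mathbf 1_{\{b_i=b\}}\mid P],\qquad b'\mapsto\E[f'\mathbf 1_{\{b_i=b'\}}\mid P'].
\end{equation*}
Multiplying its conclusion by $\Lambda_{i-1}\PP(P)\PP(P')$ and summing over the cells gives
\begin{equation*}
\left|\E\,\Lambda_if(x)f'(y)-\E\,\Lambda_{i-1}f(x)f'(y)\right|\leq n^{-10}\,\E\Lambda_{i-1}.
\end{equation*}
The choice $f=f'=\mathbf 1_{\Omega_i}$ shows inductively that $\E\Lambda_i\leq(1+n^{-10})^i\leq2$. Now sum over $1\leq i\leq r$ and recall that $r\leq n$. For all real functions $f,f'$ that vanish outside $\Omega$, we obtain
\begin{equation}
\left|\E\,\Lambda_rf(x)f'(y)-\E f(x)f'(y)\right|\leq2n^{-9}\|f\|_\infty\|f'\|_\infty. \label{mix}
\end{equation}

\textbf{Step 3: a functional of the next level.} For $x\in\Omega$ and $1\leq i\leq r$, choose $v_i(x)\in V_j(b_i(x))$ with $\ip{v_i(x)}{x}\geq1-43\eta_j$. By (\ref{root}) we can also choose $u(x)=\pm u_{b_0(x)}$ with $\ip{u(x)}{x}\geq1-86\eta_j$. Put
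\begin{equation*}
\psi(x)=\frac1{4r}\sum_{i=1}^rv_i(x),\qquad\varphi(x)=\frac12u(x)+\psi(x).
\end{equation*}
Define
\begin{equation*}
Q(x,y)=\ip{\varphi(x)-\psi(y)}{x-y}-(1-99\eta_j)
\end{equation*}
on $\Omega\times\Omega$, and $Q=0$ elsewhere. Note that $|Q|\leq2$.

If $\Lambda_r(x,y)\neq0$, then $\varphi(x)-\psi(y)$ has the form (\ref{rec}); the triples are distinct because the letters $b_i(x)$ are. So this vector belongs to $V_{j+1}(b_0(x))$. Since $j+1\leq L$ and $\|x-y\|\leq1$, its value on $x-y$ is at most $1+\eps-\eta_{j+1}\leq1-99\eta_j$. Therefore
\begin{equation}
\E\,\Lambda_rQ\leq0. \label{neg}
\end{equation}

On the other hand, $\ip{\varphi(x)}{x}+\ip{\psi(y)}{y}\geq1-65\eta_j$ on $\Omega\times\Omega$. Apply (\ref{rare}) to $A_0$, first conditionally on $x$ and then conditionally on $y$. Outside an event of probability at most $4e^{-\eps^2\sigma}$, both $\ip{\varphi(x)}{y}$ and $\ip{\psi(y)}{x}$ are at most $\eps$ on $\Omega\times\Omega$, and so $Q\geq32\eps$ there. It follows that
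\begin{equation}
\E Q\geq32\eps n^{-2}-12e^{-\eps^2\sigma}\geq\eps n^{-2}. \label{pos}
\end{equation}

Finally, expand the two mixed inner products in coordinates. This writes $Q$ as a sum of $2n+3$ products $f(x)f'(y)$, in which $f$ and $f'$ vanish outside $\Omega$ and $\|f\|_\infty\|f'\|_\infty\leq\sqrt k$. By (\ref{mix}), $|\E\,\Lambda_rQ-\E Q|\leq n^{-7}$. This contradicts (\ref{neg}) and (\ref{pos}). The set $A$ therefore does not exist, and $\log\eq(X,\eps)\leq5k\sigma^3=5n^{1/2+3/L}$.
\end{proof}

\section{The lower bound}

The next proof combines three familiar devices: the splitting of chaining increments into large and small coordinates (see \cite{Ta}), the stabilization argument of James \cite{Ja}, and the use of the Sauer--Shelah lemma as in \cite{AM}.

\begin{proposition}
\label{averages}Let $0<\eps<1/2$. Let $w_1,\ldots,w_d\in X$ satisfy $\|w_i\|\geq1$ and $\E\|\sum\xi_iw_i\|\leq M$, where $\max\{\log d,1/\eps\}\leq M\leq d$. Then
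\begin{equation*}
\log\eq(X,\eps)\geq dM^{-C/\eps}-C.
\end{equation*}
\end{proposition}

\begin{proof}
Put $\delta=\eps/20$ and $T=\{(f(w_i))_{i\leq d}:f\in X^*,\ \|f\|_*\leq1\}$. Then $\|\sum z_iw_i\|=\sup_{t\in T}\ip{t}{z}$. By the contraction principle, $\E\sup_T\ip{g}{t}\leq CM\sqrt{\log d}\leq CM^2$.

For $l\geq0$, take a $CM^22^{-l/2}$-net of $T$ with at most $\exp(2^l)$ points, and let $\pi_lt$ be a point of it nearest to $t$. Set $\pi_{-1}t=0$ and $\Delta_lt=\pi_lt-\pi_{l-1}t$. The vector $\Delta_lt$ takes at most $\exp(2^{l+1})$ values, and $|\Delta_lt|\leq CM^22^{-l/2}$. There is $l_0\leq C\log d\leq CM$ such that $\|t-\pi_{l_0}t\|_1\leq1$ for all $t\in T$.

Let $\beta=c_0\delta/M$, where $c_0$ is a small universal constant. Obtain $\Delta_l''t$ from $\Delta_lt$ by replacing with zero every coordinate of absolute value greater than $\beta2^{-l}$. The deleted part has $\ell_1$ norm at most $2^l|\Delta_lt|^2/\beta\leq CM^4/\beta$. Put $t''=\sum_{l=0}^{l_0}\Delta_l''t$ and $t'=t-t''$. Then $\|t'\|_1\leq CM^7$.

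Form $I_0\subset[d]$ by including each index independently with probability $\mu=\beta^2M^{-4}\geq cM^{-8}$. We may assume that $\mu d\geq8$, as the assertion is otherwise trivial. The variable $\sum_{i\in I_0}\xi_i(\Delta_l''t)_i$ has variance at most $C\beta^22^{-l}$ and terms bounded by $\beta2^{-l}$. By (\ref{Bern}), the expected maximum of its absolute value over $t$ is at most $C\beta$. The sum over $l\leq l_0$ is at most $\delta/4$ if $c_0$ is small enough. By the inequalities of Markov and Chebyshev, we can therefore fix $I_0$ with $|I_0|\geq\mu d/2$ such that
\begin{equation}
\E\sup_{t\in T}\Big|\sum_{i\in I}\xi_it_i''\Big|\leq\delta \label{noise}
\end{equation}
for $I=I_0$. Jensen's inequality extends (\ref{noise}) to all $I\subset I_0$.

Define $\Phi(I)=\sup_{t\in T}\sum_{i\in I}|t_i'|$. For $i\in I_0$ we have $\sup_T|t_i|\geq1$ and, by (\ref{noise}), $\sup_T|t_i''|\leq\delta$. So $1/2\leq\Phi(I)\leq CM^7$ for nonempty $I\subset I_0$. Start from $I=I_0$. As long as there is $J\subset I$ with $|J|\geq|I|/12$ and $\Phi(J)\leq(1-\delta)\Phi(I)$, replace $I$ by $J$. This stops after at most $C\delta^{-1}\log M$ steps, at a set $I$ with $|I|\geq dM^{-C/\eps}$ and
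\begin{equation}
\Phi(J)>(1-\delta)\Phi(I)\qquad(J\subset I,\ |J|\geq|I|/12). \label{stable}
\end{equation}

Let $\xi,\xi'$ be independent and uniform on $\{-1,1\}^I$, and let $z=(\xi-\xi')/2$. We always have $\sup_T\ip{t'}{z}\leq\Phi(I)$. Call $z$ bad if $\sup_T\ip{t'}{z}<(1-2\delta)\Phi(I)$. The support $D$ of $z$ has at least $|I|/3$ elements, except with probability $e^{-|I|/18}$. Given such a $D$, the vector $z$ is uniform on $\{-1,1\}^D$.

The bad vectors with support $D$ shatter no $J\subset D$ with $|J|\geq|D|/4$. Indeed, (\ref{stable}) gives $t$ with $\sum_J|t_i'|>(1-\delta)\Phi(I)$, and every $z$ that has the signs of $t'$ on $J$ satisfies
\begin{equation*}
\ip{t'}{z}\geq2\sum_{i\in J}|t_i'|-\Phi(I)>(1-2\delta)\Phi(I).
\end{equation*}
By the Sauer--Shelah lemma, $z$ is bad with probability at most $2e^{-|I|/24}$.

Now condition each of $\xi$ and $\xi'$ on the event that the supremum in (\ref{noise}) is at most $2\delta$. This event has probability at least $1/2$, so $z$ is now bad with probability at most $8e^{-|I|/24}$. When $z$ is not bad, the bound $2\delta\leq4\delta\Phi(I)$ gives
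\begin{equation*}
(1-6\delta)\Phi(I)\leq\Big\|\sum_{i\in I}z_iw_i\Big\|\leq(1+4\delta)\Phi(I).
\end{equation*}
The ratio of the two bounds is at most $1+\eps$. Apply (\ref{sample}) to the random vector $\frac12\sum_I\xi_iw_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
Identify $X$ with $\R^n$ as in Theorem \ref{Kconv}. By the volume estimate that follows it, there is $\rho=c/\log n$ such that every translate of $\rho K$ has Gaussian measure at most $e^{-2n}$. Set $\tau=\eps\rho/100$.

By Sudakov's inequality, the polar body $K^\circ$ contains a $Cn^{-1/4}$-net $T$ with $|T|\leq e^{\sqrt n}$. For $v\in K^\circ$ let $\pi v$ be a nearest point of $T$, and put
\begin{equation*}
p(z)=\max_{t\in T}|\ip{t}{z}|,\qquad q(z)=\sup_{v\in K^\circ}\ip{v-\pi v}{z}.
\end{equation*}
Then $q$ is $Cn^{-1/4}$-Lipschitz and $\left|\|z\|-q(z)\right|\leq p(z)$. Let $W=\{z:p(z)\leq\tau\}$.

\textbf{Case 1:} $\gamma_n(W)\geq e^{-n}$. Let $x,y$ be independent Gaussian vectors conditioned to lie in $W$. Then $\|x-y\|$ and $q(x-y)$ differ by at most $2\tau$. Conditioning on $y$ shows that $\PP\{\|x-y\|\leq\rho\}\leq e^{-n}$, so a median $m$ of $q(x-y)$ is at least $\rho-2\tau$. Concentration on the convex set $W\times W$ gives
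\begin{equation*}
\PP\left\{\left|\|x-y\|-m\right|>3\tau\right\}\leq C\exp(-c\tau^2\sqrt n).
\end{equation*}
Since $m+3\tau\leq(1+\eps)(m-3\tau)$, the theorem follows from (\ref{sample}).

\textbf{Case 2:} $\gamma_n(W)<e^{-n}$. Markov's inequality gives $\gamma_n(2K)\geq1/2$. By Anderson's inequality, at least $e^n/2$ translates of $W$ are needed to cover $2K$. Hence $K$ contains at least $e^n/2$ points that are $\tau/2$-separated with respect to $p$.

Regard $K$ as a class of functions on $T$, and apply Theorem \ref{RV} with $\alpha=1/\log n$. Here $\log^\alpha(C|T|)\leq e$ and $\log(C|T|/(\alpha\tau))\leq2\sqrt n$. We obtain points $t_1,\ldots,t_d\in K^\circ$, with $d=\lceil c\sqrt n\rceil$, that are $\theta$-shattered by $K$ for $\theta=c\tau/\log n$.

Let $x_\xi\in K$ realize the sign pattern $\xi$, and set $w_i=2\theta^{-1}\E\,\xi_ix_\xi$. Then $\|w_i\|\geq\ip{t_i}{w_i}\geq1$. By Theorem \ref{Kconv},
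\begin{equation*}
\E\Big\|\sum_{i=1}^d\xi_iw_i\Big\|\leq C\theta^{-1}\log n\leq\log^4n.
\end{equation*}
Proposition \ref{averages} with $M=\log^4n$ completes the proof.
\end{proof}

\section{Remaining proofs}

\begin{proof}[Proof of Corollary \ref{exponent}]
The lower bound on $h$ is Theorem \ref{lower}. For the upper bound, note that $\eq(X,\eps)$ is non-decreasing in $\eps$, and apply Theorem \ref{upper} with the largest $L$ such that $10^{-3L-2}\geq\eps$. This $L$ is at least $\max\{2,c\log(1/\eps)\}$.

By definition, $n(m,\eps)$ is the least $n$ with $h(n,\eps)\geq\log m$. A comparison of volumes shows that it tends to infinity with $m$. The second line of the corollary therefore follows by inverting the first.
\end{proof}

\begin{proof}[Proof of Corollary \ref{noconc}]
If the probability were smaller, (\ref{sample}) would give $\eq(X,\eps)>\exp(5n^{1/2+3/L})$, contrary to Theorem \ref{upper}.
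\end{proof}

\end{document}
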